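\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\T{\mathbb{T}}
\def\F{\mathcal{F}}
\def\I{\mathcal{I}}
\def\LL{\mathcal{L}}
\def\Q{\mathcal{Q}}
\def\bA{\mathbf{A}}
\def\dv{\operatorname{div}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Splash singularities for two-fluid interfaces]{On the existence of ``splash'' singularities for two-fluid interfaces with almost four derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct irrotational solutions of the two-dimensional two-fluid Euler system with surface tension in which two drops come into contact in finite time while the interface stays bounded in $C^{3,\gamma}$. Here $\gamma<1$ and the positive densities are arbitrary, and there is no external force. Fefferman, Ionescu and Lie ruled out self-intersection under a $C^4$ bound. Our solutions miss their regularity hypotheses by an arbitrarily small fraction of a derivative. In particular, a two-fluid splash does not require the curvature, or even its derivative, to blow up.
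\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study two perfect fluids in the plane, separated by an interface with surface tension, and ask how regular the interface can be at the moment when it touches itself. Fefferman--Ionescu--Lie \cite{FIL} proved that such a ``splash'' is incompatible with a $C^4$ bound. We will show that it is compatible with a $C^{3,\gamma}$ bound, for every $\gamma<1$.

The fluids occupy open sets $\Omega^1(t),\Omega^2(t)$, whose common boundary $\Gamma_t$ is parametrized by $z(\alpha,t)$. Their densities are constants $\rho_1,\rho_2$, and $\sigma>0$ is the surface tension. For irrotational flow without gravity, the velocities and pressures satisfy
\begin{equation}\label{euler}
\begin{cases}
\rho_j(\partial_tu^j+u^j\cdot\nabla u^j)=-\nabla P^j,\quad \dv u^j=\operatorname{curl}u^j=0&\text{in }\Omega^j(t),\\
(z_t-u^j)\cdot z_\alpha^\perp=0,\qquad P^1-P^2=\sigma\kappa&\text{on }\Gamma_t.
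\end{cases}
\end{equation}
The curvature $\kappa$ is positive where $\Omega^1$ is convex. We write $v^j(\alpha,t):=u^j(z(\alpha,t),t)$. We first recall what is known.

\subsubsection{Local regularity} Surface tension controls the Kelvin--Helmholtz instability, and the system is locally well-posed in Sobolev spaces for embedded interfaces. See \cite{Am,CCS,SZ}.

\subsubsection{Self-intersection with one fluid} If the gap between two approaching arcs is a vacuum, they can collide while staying smooth. This was discovered by Castro--C\'ordoba--Fefferman--Gancedo--G\'omez-Serrano \cite{CCFGG1,CCFGG2}, and extended to three dimensions by Coutand--Shkoller \cite{CS1}.

\subsubsection{Self-intersection with two fluids} If the gap contains a fluid, that fluid has to be expelled. The theorem of \cite{FIL} says that a periodic interface cannot touch itself as long as
\begin{equation}\label{FILbound}
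\|z-(\alpha,0)\|_{C^4}+\|v^1\|_{C^3}+\sup|z_\alpha|^{-1}<\infty,
\end{equation}
the norms being taken in $(\alpha,t)$. Coutand--Shkoller \cite{CS2} proved a result of the same kind with vorticity; see also \cite{Hao} for magnetic fluids. The authors of \cite{FIL} left open whether contact can occur when \eqref{FILbound} fails, and suggested that the approaching waves would have to sharpen. Computations of pinch-off \cite{HLS,BT} do show unbounded curvature.

Coutand \cite{Co} proved finite-time breakdown for a heavy drop falling in a container, without deciding whether contact occurs. C\'ordoba--Enciso--Grubic \cite{CEG} constructed \emph{stationary} solutions with a self-touching $C^{2,\alpha}$ interface. Rigid bodies in a perfect fluid can collide in finite time \cite{HM,MR}. We know of no earlier example in which a two-fluid interface reaches contact dynamically with bounded curvature.

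\subsection{The main theorem} We consider two drops of fluid 1, surrounded by fluid 2 and symmetric in both coordinate axes. The upper drop is bounded by $z(\cdot,t):\T\to\mathbb{R}^2$, where $\T=\mathbb{R}/2\pi\mathbb{Z}$.

\begin{theorem}\label{main}
Assume $\rho_1\geq0$, $\rho_2>0$, $\sigma>0$. Fix $\gamma\in(0,1)$ and an integer $k\geq4$. For every sufficiently large integer $m$ there are $T>0$ and a finite-energy solution of \eqref{euler} on $[0,T)$ with the following properties.
\begin{itemize}
\item For $t<T$ the two drops are disjoint, and $z,u^1,u^2$ are of class $C^k$ up to the interface.
\item The drops are uniformly convex. Their distance is $(c+o(1))(T-t)^m$, with $c>0$, and at time $T$ they touch at exactly one point.
\item Up to the time of contact, $\inf|z_\alpha|>0$ and
\begin{equation}\label{ourbound}
z\in C^{3,\gamma}(\T\times[0,T]),\quad v^1\in C^{2,\gamma}(\T\times[0,T]),\quad v^2\in C^{\gamma}(\T\times[0,T]).
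\end{equation}
\item At the lowest point of the upper drop, with $s$ the arclength,
\begin{equation}\label{rate}
\sigma\,\partial_s^2\kappa=(1+o(1))\,\frac{\rho_2\,m(m+1)}{(T-t)^2}\qquad\text{as }t\to T.
\end{equation}
\end{itemize}
\end{theorem}

Thus the exponents $4$ and $3$ in \eqref{FILbound} cannot be replaced by $3+\gamma$ and $2+\gamma$ in a general no-splash criterion. The waves need not sharpen: in \eqref{rate} only the fourth derivative of the interface is large.

\begin{remark}
(i) Our interface consists of two closed curves, whereas in \cite{FIL} it is one periodic curve. We do not construct an example of the latter type. Before the splash our solutions have arbitrarily high finite regularity; we do not claim that they are $C^\infty$, or that they are stable.

(ii) The collision is a grazing one. Near the contact the gap has width about $a+x^2$, with $a\approx(T-t)^m$, so the expelled fluid has velocity about $-a'x/(a+x^2)$. Its pressure varies by about $a''$ over the distance $\sqrt a$, which corresponds to the H\"older class $C^{2-4/m}$. Surface tension adds two derivatives. The difficulty is to make the drops approach in this way without a force.

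(iii) We construct the solution backward from the singular time, by correcting an accurate approximate solution. This strategy goes back to Merle \cite{Me}; for its use with finite regularity see Krieger--Schlag--Tataru \cite{KST}. Our energy estimates use only time derivatives, in the spirit of Dafermos--Hrusa \cite{DH}.
\end{remark}

\subsubsection{Notation} The letter $C$ denotes constants that depend only on $\rho_1,\rho_2,\sigma,\gamma$ and on the number of derivatives under consideration. It is essential that \emph{$C$ never depends on $m$}. The constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $m$ and on the chosen approximate solution, but not on $t$ or on regularization parameters. We write $f=O_J(t^N)$ in $X$ if $f\in C^J((0,T];X)$ and $\sum_{j\leq J}\|f^{(j)}\|_X\lesssim t^N$. Primes denote time derivatives, and $T$ is decreased whenever necessary. The system is reversible, so from now on \emph{the contact takes place at $t=0$} and we work on $(0,T]$.

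In section \ref{prelim} we reduce \eqref{euler} to a scalar equation and prove estimates that are uniform in the width of the gap. In section \ref{tech} we construct the solution. In section \ref{completion} we determine its regularity.

\section{Proof of the main theorem, I: preliminary reductions}\label{prelim}

\subsection{The equations on the interface} By symmetry it suffices to work in the upper half-plane, with the real axis acting as a wall. The map $Z(x+iy):=\tan((x+iy)/2)$ sends the half-cylinder $\{x\in\T,\,y>0\}$ conformally onto this half-plane minus the point $i$. Let $\lambda:=|Z'|^2$. The circle $|Z-i|=1$, which touches the wall, is the image of the graph $y=h_*(x)$, where
\[
e^{-h_*}=\tfrac13\big(\cos x+\sqrt{3+\cos^2x}\big).
\]
The function $h_*$ is smooth and comparable to $\sin^2(x/2)$, and $\lambda$ is smooth and positive near its graph. We describe a nearby interface $y=h(x)$ by
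\[
q(x):=\int_{h_*(x)}^{h(x)}\lambda(x,y)\,dy,
\]
so that $h$ is a smooth function of $(x,q)$. The drop has area $\pi$ when $q$ has mean zero. All configurations $q$, variations $w$ and velocities $v$ below are \emph{even functions of mean zero} on $\T$. Equations and their right-hand sides are even, and are understood \emph{modulo constants}.

Given $v$, let $\Phi(x):=\int_0^xv$, an odd periodic function. Let $\psi_1$ and $\psi_2$ be the bounded harmonic functions in $\{y>h\}$ and $\{0<y<h\}$ that equal $\Phi$ on $y=h$, with $\psi_2=0$ on $y=0$. Define
\[
p_j=p_j(q)v:=(\partial_y\psi_j-h_x\partial_x\psi_j)|_{y=h},\qquad \partial_x(M(q)v):=\rho_1p_1-\rho_2p_2.
\]
Then $M$ is symmetric and $\la Mv,v\ra=\sum_j\rho_j\int|\nabla\psi_j|^2$.

For $v=q'$ the $\psi_j$ are the stream functions of irrotational flows that satisfy the kinematic conditions. The potentials, given by $\nabla\phi_j=(-\partial_y\psi_j,\partial_x\psi_j)$, are even and single-valued, and $\partial_x[\phi_j(x,h)]=-p_j$. Bernoulli's law reads $\rho_j(\partial_t\phi_j+|\nabla\phi_j|^2/2\lambda)+P^j=\text{const}$. Restricting it to $y=h$, we see that \eqref{euler} reduces to
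\begin{equation}\label{eq}
\F(q):=\I(q)+DV(q)=0,\qquad \I(q):=(Mq')'+\rho_2b_2-\rho_1b_1,
\end{equation}
where $V$ is $\sigma$ times the length of the interface, and
\[
b_j:=\frac{p_j^2+2h_xp_jq'-(q')^2}{2\lambda(1+h_x^2)},\qquad DV(q)=-\sigma\kappa=-F_1q_{xx}+F_0.
\]
Here $F_1>0$ and $F_0$ are smooth functions of $(x,q,q_x)$. Note that $q=0$ is an equilibrium.

By Hadamard's formula, $\rho_2b_2-\rho_1b_1$ is the gradient in $q$ of $-\frac12\la M(q)v,v\ra$ at $v=q'$. So \eqref{eq} is the Euler--Lagrange equation of
$L(q,v):=\frac12\la M(q)v,v\ra-V(q)$; compare \cite{BB}. The linearization of $\F$ along a path $q$ is therefore
\begin{equation}\label{lin}
\LL_qw=(Mw'+Bw)'-B^*w'+Aw,
\end{equation}
where $Bw:=DM[w]q'$ and $\la Aw,w\ra:=D^2V[w,w]-\frac12\la D^2M[w,w]q',q'\ra$.

\subsection{Estimates in the thin layer} Fix a small constant $\delta$ and a large constant $c_0$. For $a\in[0,1]$ let
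\[
r=r_a(x):=(a+\sin^2(x/2))^{1/2},\qquad x\in[-\pi,\pi].
\]
We call $q$ \emph{$a$-admissible} if $\|q\|_{H^2}\leq\delta$ and $c_0^{-1}r^2\leq h\leq c_0r^2$. The case $a=0$ is that of touching drops. For $\beta\in[0,2]$ let
\[
\|w\|_\beta:=\sup r^{\beta-2}|w|+\|w\|_{C^{1,1/4}}.
\]
In particular $\|w\|_2\leq C\|w\|_{H^2}$.

In the coordinates $d\xi=dx/r^2$, $\eta=y/h$, fluid 2 fills the strip $0<\eta<1$. The variable $\xi$ ranges over a circle if $a>0$ and over $\mathbb{R}$ if $a=0$. The Dirichlet integral becomes $\int\bA\nabla\psi\cdot\nabla\psi\,d\xi d\eta$, and
\[
p_2=r^{-2}(\bA\nabla\psi_2)\cdot e_\eta\big|_{\eta=1},\qquad
\bA:=\begin{pmatrix}h/r^2&-\eta h_x\\-\eta h_x&(1+\eta^2h_x^2)r^2/h\end{pmatrix}.
\]
The matrix $\bA$ is uniformly elliptic and bounded in $C^{1/4}$. We say that $f=O(r^\nu)$ in $C^{l,\alpha}_\xi$ if its $C^{l,\alpha}$ norm in these coordinates, on each set $|\xi-\xi_0|\leq1$, is $O(r(\xi_0)^\nu)$.

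Suppose that $\bA$ is bounded in $C^\alpha_\xi$, that $F=O(r^\nu)$ in $C^\alpha_\xi$, and that $f=O(r^\nu)$. Then
\begin{equation}\label{schauder}
\dv(\bA\nabla\chi)=\dv F+f,\quad\chi|_{\eta=0,1}=0\quad\Longrightarrow\quad\chi=O(r^\nu)\text{ in }C^{1,\alpha}_\xi,
\end{equation}
uniformly in $a$. Indeed, by Poincar\'e's inequality in $\eta$, the $H^1$ estimate holds with the weights $e^{-c|\xi-\xi_0|}$ for small $c$. The function $1/r$ is Lipschitz in $\xi$ and bounded below, so $r^\nu$ varies at most polynomially. This gives local $H^1$ bounds, and the Schauder estimates \cite{GT} give \eqref{schauder}. The same holds with one more derivative on $\bA,F,f,\chi$. For $a=0$ the argument gives existence and uniqueness among functions of polynomial growth.

\begin{lemma}\label{point}
If $q$ is $a$-admissible and $\beta=\beta_0+\dots+\beta_l$, then
\[
|D^lp_2[w_1,\dots,w_l]v|\leq Cr^{1-\beta}\|v\|_{\beta_0}\prod_{i=1}^l\|w_i\|_{\beta_i}.
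\]
The same bound holds for $p_1$ without the factor $r^{1-\beta}$. If $\beta_0=2$, then $\|v\|_{\beta_0}$ may be replaced by $\|v\|_{C^{1/4}}$.
\end{lemma}

\begin{proof}
Normalize the norms to be $1$. Then $\Phi=O(r^{3-\beta_0})$ in $C^{1,1/4}_\xi$. A derivative of $\bA$ in directions $w_i$ is $O(\prod r^{-\beta_i})$ in $C_\xi^{1/4}$. Apply \eqref{schauder} to $\psi_2-\eta\Phi$, and then inductively to the differentiated equations. We obtain
\begin{equation}\label{psi}
D^l\psi_2[w_1,\dots,w_l]=O(r^{3-\beta})\quad\text{in }C^{1,1/4}_\xi,
\end{equation}
which gives the bound for $p_2$. Fluid 1 is flattened by $y\mapsto y-h(x)$, and does not degenerate.
\end{proof}

When $a=0$, the maps above are smooth for the norm $\|\cdot\|_0$. In other directions we \emph{define} their derivatives by the differentiated boundary value problems. By the uniqueness in \eqref{schauder}, these objects are the locally uniform limits, on $x\neq0$, of those attached to $a$-admissible configurations converging to $q$ as $a\to0$, for example $q+a\cos x$. The uniform bounds allow us to pass to this limit in \eqref{lin}.

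Now apply any number of time derivatives and variations to $\I$. The result is a sum of multilinear expressions in derivatives of $q$ and of the variations. Measure the factors of one such expression in norms $\|\cdot\|_{\beta_i}$, with sum of indices $\beta$. By Lemma \ref{point} it is bounded, modulo a constant, by the product of the norms times $C(1+\int_{|x|}^\pi r^{1-\beta}dx)$. Relative to this product, it is therefore
\begin{equation}\label{Ibound}
\begin{split}
&\leq C\text{ in }L^\infty\text{ if }\beta\leq1,\qquad \leq C\text{ in }L^2\text{ if }\beta\leq2,\\
&\leq Ca^{-3/4}\text{ in }L^2\text{ if }\beta\leq4.
\end{split}
\end{equation}
The map $DV$ is smooth from $H^2$ to $L^2$ and from $W^{2,\infty}$ to $L^\infty$.

\subsection{The kinetic energy} Let $|v|_M^2:=\la M(q)v,v\ra$, and let $|\cdot|_*$ be the dual norm. The \emph{energy norm} of a variation $w$ is $\|w\|_{H^1}$, and that of a velocity $v$ is $|v|_M$.

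\begin{lemma}\label{forms}
If $q$ is $a$-admissible then $C^{-1}\|v\|_{H^{-1}}\leq|v|_M\leq C\|v\|_{L^2}$. Moreover,
$|\la D^lM[w_1,\dots,w_l]v_1,v_2\ra|$ is at most $C$ times a product of norms of the $l+2$ arguments. Any two arguments may be measured in their energy norms, the remaining $w_i$ in $\|\cdot\|_0$, and the remaining $v_i$ in $\|\cdot\|_{1/8}$.
\end{lemma}

\begin{proof}
We treat fluid 2; the upper bounds for fluid 1 are the same without weights. The Dirichlet integral of $\eta\Phi$ is at most $C\int(r^2v^2+\Phi^2/r^2)\,dx$, which is at most $C\|v\|^2_{L^2}$ by Hardy's inequality. The lower bound follows from $\Phi^2\leq h\int_0^h(\partial_y\psi_2)^2dy$.

Next we differentiate $\int\bA\nabla\psi[v_1]\cdot\nabla\psi[v_2]$. Call the two distinguished arguments rough. If $v_1$ is rough, we may freeze $\psi[v_1]$ at the base point $q$, since $\psi[v_2]$ solves the elliptic equation; similarly for $v_2$. Otherwise we differentiate first in a rough direction $w_1$, which for the same reason gives $\int D\bA[w_1]\nabla\psi[v_1]\cdot\nabla\psi[v_2]$. After the remaining differentiations, no derivative of $\psi$ involves both rough arguments.

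Normalize the non-rough arguments. Derivatives of $\bA$ in non-rough directions are bounded. A derivative of $\psi$ without rough arguments has gradient $O(r^{3-1/8})$, by \eqref{psi}. Multiply this by a derivative of $\bA$ involving one rough $w$. The squared norm of the product in $L^2(d\xi d\eta)$ is at most
\[
C\int(w^2+r^4w_x^2)\,r^{-1/4}\,dx\leq C\|w\|_{H^1}^2.
\]
Hence, by the $H^1$ estimate for the differentiated equations, a derivative of $\psi$ with one rough argument has its gradient bounded in $L^2$ by the energy norm of that argument. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

The derivatives of $V$ satisfy the analogous bound, with two arguments in $H^1$ and the others in $C^1$.

\section{The main technical proposition}\label{tech}

We start with the Taylor polynomial of the solution at the time of contact. Let $n:=\lceil9m/8\rceil$ and
\[
q^\flat:=\sum_{j=0}^{m-3}t^jq_j,\qquad q^\sharp:=\sum_{j=m-2}^{n+2}t^jq_j,\qquad\LL^\flat:=\LL_{q^\flat}.
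\]

\begin{lemma}\label{taylor}
There are arbitrarily small $q_0,\dots,q_{m-3}\in W^{2,\infty}$ and $q_{m-2},\dots,q_{n+2}\in H^2$ such that
\[
q_0(0)=\dots=q_{m-1}(0)=0,\qquad q_m(0)>0,
\]
and the Taylor coefficients of order $\leq n$ of the smooth $L^2$-valued function $G(t):=\F(q^\flat)+\LL^\flat q^\sharp$ vanish at $t=0$.
\end{lemma}

We prove this in subsection \ref{ptaylor}. Fix such coefficients and set
\[
a(t):=q_m(0)\,t^m,\qquad\Q_J:=\{q^\flat+q^\sharp+w:\ w=O_J(t^{m+1})\text{ in }H^2\}.
\]
Since the $q_j$ are even, $|q_j|\lesssim x^2$ for $j\leq m-3$, and $|q_j-q_j(0)|\lesssim|x|^{3/2}\lesssim a^{-1/4}r^2$ for all $j$. Therefore, if $q\in\Q_J$, $j\leq J$ and $m$ is large, then
\begin{equation}\label{class}
\partial_t^j(q-q^\flat-a)=o(t^{-j}r^2),\qquad\|\partial_t^j(q-q^\flat)\|_{H^2}\lesssim t^{m-2-j},
\end{equation}
uniformly in $x$ as $t\to0$, with $r=r_{a(t)}$.

\begin{definition}
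A path $q\in C^J((0,T];H^2)$ is \emph{regular of order $J$ and rate $\mu\geq1$} if each $q(t)$ is $\tilde a(t)$-admissible for some $\tilde a(t)\geq0$ and, in the corresponding norms, for $j\leq J$,
\[
\|q'\|_0\leq\mu/t,\quad\|q'\|_{1/8}\leq\delta,\quad\|q''\|_{1/8}\lesssim1,\quad\|q^{(j)}\|_0+\|q^{(j)}\|_{H^2}\lesssim t^{-j}.
\]
\end{definition}

The path $q^\flat$ is regular of rate $1$, with $\tilde a=0$. By \eqref{class}, every path in $\Q_J$ is regular of rate $2m$, with $\tilde a=a$. This difference of rates is the reason for the two stages of the construction below.

\begin{lemma}\label{compare}
If $q\in\Q_{J+2}$ and $w=O_{J+2}(t^N)$ in $H^2$, then
$(\LL_q-\LL^\flat)w=O_J(t^{N+m/4-C})$ in $L^2$. Moreover $\F(q^\flat+q^\sharp)=O_J(t^{9m/8-C})$ in $L^2$.
\end{lemma}

\begin{lemma}\label{linear}
Let $q$ be regular of order $J+6$ and rate $\mu$. If $F=O_{J+6}(t^N)$ in $L^2$ and $N\geq C\mu$, then $\LL_qw=F$ has a solution $w=O_J(t^{N-C})$ in $H^2$.
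\end{lemma}

\begin{lemma}\label{nonlinear}
For every $J$ there are $J_0$ and $N_0$, independent of $m$, with the following property. If $m$ is large, $\bar q\in\Q_{J_0+2}$, and $\F(\bar q)=O_{J_0}(t^{N_0m})$ in $L^2$, then \eqref{eq} has a solution in $\Q_J$.
\end{lemma}

These lemmas are proved in subsections \ref{pcompare}--\ref{pnonlinear}. They imply the main result of this section.

\begin{proposition}\label{TechProp}
For every $J$ and all sufficiently large $m$, equation \eqref{eq} has a solution $q\in\Q_J$.
\end{proposition}

\begin{proof}
Start from $q^\flat+q^\sharp$, which is smooth in time. Suppose that $q$ is in the class $\Q$ and $\F(q)=O(t^N)$, with $N\geq9m/8-C$; we count time derivatives at the end. Lemma \ref{linear}, with $\mu=1$, gives $w=O(t^{N-C})$ such that $\LL^\flat w=-\F(q)$. For large $m$ the paths $q+\theta w$, $\theta\in[0,1]$, are in the class $\Q$. By Lemma \ref{compare},
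\[
\F(q+w)=\int_0^1(\LL_{q+\theta w}-\LL^\flat)w\,d\theta=O(t^{N+m/4-C}).
\]
Each step loses at most eight time derivatives and, for large $m$, gains a factor $t^{m/8}$. So $8N_0$ steps produce a path to which Lemma \ref{nonlinear} applies. The number of steps, the number of derivatives used, and hence all the constants $C$, are fixed before $m$ is chosen.
\end{proof}

\subsection{Proof of Lemma \ref{taylor}}\label{ptaylor} Let $\mathcal X$ be the Banach space of sequences $(q_0,\dots,q_{n+2})$ with the stated regularity and with $q_j(0)=0$ for $j<m$. For $j\leq m-3$ we have $\|q_j\|_0\leq C\|q_j\|_{W^{2,\infty}}$, with $a=0$. By \eqref{Ibound}, the Taylor coefficients $G_0,\dots,G_n$ of $G$ are smooth functions on a neighborhood of $0\in\mathcal X$, with values in $L^2$.

For $j\leq m-3$, the polynomial $q^\sharp$ enters $G_j$ only through $\I$, and only through $q_{m-2}$ and $q_{m-1}$. These vanish at $x=0$, so their norms $\|\cdot\|_1$ are finite. By \eqref{Ibound}, $G_j$ is then a smooth function with values in $L^\infty$. We have obtained a smooth map
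\[
(G_j):\mathcal X\longrightarrow(L^\infty)^{m-2}\times(L^2)^{n-m+3},
\]
defined near $0$ and vanishing there. Its derivative at $0$ is
\[
(w_j)\longmapsto(Kw_j+c_jMw_{j+2})_{0\leq j\leq n},
\]
where $K:=D^2V(0)$, $M=M(0)$ and $c_j:=(j+1)(j+2)$.

We claim that the extended map
\begin{equation}\label{onto}
(w_j)\longmapsto\Big((Kw_j+c_jMw_{j+2})_{j\leq n},\ (w_j(0))_{j\leq m}\Big)
\end{equation}
is onto, from $(H^2)^{n+3}$ to $(L^2)^{n+1}\times\mathbb{R}^{m+1}$. On the subspace $w_{n+1}=w_{n+2}=0$ its first component is triangular, with the Fredholm operator $K$ on the diagonal. So the range is closed and of finite codimension. Suppose that $((v_j),(\mu_j))$ annihilates the range, and set $v_j=0$, $\mu_j=0$ for all other indices. Then, in the sense of distributions and modulo constants,
\[
Kv_j+c_{j-2}Mv_{j-2}+\mu_j\delta_0=0,\qquad0\leq j\leq n+2,
\]
where $\delta_0$ is the Dirac mass at $x=0$. By Lemma \ref{forms}, $M$ is bounded and injective on $L^2$. Since $\delta_0\notin L^2$, the condition $v_j=0$ implies $\mu_j=0$ and $v_{j-2}=0$. Starting from $v_{n+1}=v_{n+2}=0$, we find that all $v_j$ and $\mu_j$ vanish. This proves the claim.

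If $j\leq m-3$ and $w_{j+2}(0)=0$, then $Mw_{j+2}\in L^\infty$ by \eqref{Ibound}. If also $Kw_j+c_jMw_{j+2}\in L^\infty$, it follows that $w_j\in W^{2,\infty}$. So \eqref{onto} shows that the derivative of $(G_j)$ on $\mathcal X$ is onto, and that its kernel contains an element $\mathbf w$ with $w_m(0)=1$.

We now use Lyusternik's theorem \cite[\S0.2]{IT}: if a $C^1$ map between Banach spaces vanishes at $0$ and has surjective derivative there, then for each $\mathbf w$ in the kernel it has zeros of the form $\epsilon\mathbf w+o(\epsilon)$. Taking $\epsilon>0$ small proves the lemma.

\subsection{Proof of Lemma \ref{compare}}\label{pcompare} For $\theta\in(0,1]$ let $q_\theta:=q^\flat+\theta(q-q^\flat)$. By \eqref{class} and $\theta r_a^2\leq r_{\theta a}^2$, this path is $\theta a$-admissible, and $\|q_\theta^{(j)}\|_0\lesssim t^{-j}$ in the corresponding norm. We have
\[
(\LL_q-\LL^\flat)w=\int_0^1D^2\F(q_\theta)[q-q^\flat,w]\,d\theta;
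\]
the limit at $\theta=0$ was identified after Lemma \ref{point}. In the time derivatives of the integrand, measure the derivatives of $q-q^\flat$ and of $w$ in $\|\cdot\|_2$, and those of $q_\theta$ in $\|\cdot\|_0$. By \eqref{Ibound} and \eqref{class}, the $L^2$ norm is
\[
\lesssim(\theta a)^{-3/4}\,t^{m-C}\,t^N\lesssim\theta^{-3/4}\,t^{N+m/4-C}.
\]
This is integrable in $\theta$, which proves the first claim. For $q=q^\flat+q^\sharp$ we have
\[
\F(q)=G+\int_0^1(\LL_{q_\theta}-\LL^\flat)q^\sharp\,d\theta.
\]
The first term is $O_J(t^{n-J})$. The second is $O_J(t^{5m/4-C})$, by the estimate just proved.

\subsection{Proof of Lemma \ref{linear}}\label{plinear} Let $\Pi$ be the orthogonal projection onto the span of $\cos x,\dots,\cos\nu x$. Let $\chi_\epsilon(t):=\chi(t/\epsilon)$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. We solve the ordinary differential equation
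\[
\Pi\LL_qw=\chi_\epsilon\Pi F,\qquad w=0\text{ for }t\leq\epsilon,
\]
and prove bounds independent of $\nu$ and $\epsilon$. The lemma then follows by weak compactness. Put $e(W)^2:=|W'|_M^2+\|W\|_{H^1}^2$ and $e_j:=e(w^{(j)})$.

\emph{Step 1: the energy inequality.} Suppose that $W=\Pi W$ vanishes near $t=0$, and that
\begin{equation}\label{normal}
\Pi\big[(MW')'+(B-B^*)W'+AW-R_1-R_2\big]=0,
\end{equation}
where, with $f$ a constant multiple of $t^N$,
\begin{equation}\label{Rbounds}
|R_1|_*+\|R_2'\|_{H^{-1}}\leq C\mu t^{-1}e(W)+f,\qquad\|R_2\|_{H^{-1}}\leq f.
\end{equation}
We claim that $e(W)\lesssim t^N$ if $N\geq C\mu$, with a larger $C$.

By Lemma \ref{forms} and the definition of a regular path, the bilinear forms $M',B',A'$ are bounded by $C\mu/t$ in the energy norms. Their higher time derivatives are $O(t^{-C})$. Also $|\la D^2M[W,W]q',q'\ra|\leq C\delta^2\|W\|_{H^1}^2$ and $\|W\|_{L^2}^2\leq C\|W\|_{H^1}|W|_M$. So, for a large constant $C_1$,
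\[
E:=|W'|_M^2+\la AW,W\ra+C_1|W|_M^2-2\la R_2,W\ra+C_1f^2
\]
is comparable to $e(W)^2+f^2$, with constants independent of $m$. Test \eqref{normal} with $W'$. The skew term drops out, and $\la R_2,W'\ra=\la R_2,W\ra'-\la R_2',W\ra$. We get
\[
E'\leq C\mu t^{-1}E+O(t^{2N-1}).
\]
Since $E=C_1f^2$ near $t=0$, Gronwall's inequality proves the claim.

\emph{Step 2: time derivatives.} By \eqref{lin} and Leibniz's rule, $W=w^{(j)}$ satisfies \eqref{normal} with
\begin{equation}\label{Rs}
\begin{split}
R_1&=-jM'w^{(j+1)}-(j+1)B'w^{(j)}+S_1,\\
R_2&=j(B^*)'w^{(j)}-jA'w^{(j-1)}+S_2+(\chi_\epsilon F)^{(j)}.
\end{split}
\end{equation}
Here $S_1$ involves only the pairs $(w^{(i)},w^{(i+1)})$ with $i\leq j-1$, and $S_2$ only those with $i\leq j-2$. Thus
\[
|S_1|_*+\|S_2\|_{H^{-1}}+\|S_2'\|_{H^{-1}}\lesssim t^{-C}\sum_{i<j}e_i.
\]
The first two terms of $R_2$ obey the same bound in $H^{-1}$. The only terms of $R_1$ and $R_2'$ that are of level $e_j$ contain exactly one of $M',B',A'$, so they are at most $C\mu t^{-1}e_j$. Hence \eqref{Rbounds} holds inductively, and Step 1 gives $e_j\lesssim t^{N-C}$ for $j\leq J+3$.

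\emph{Step 3: two space derivatives.} We have $\partial_t^j\LL_qw=-F_1\partial_x^2w^{(j)}+R$, where
\begin{equation}\label{H2}
\|R\|_{L^2}\lesssim t^{-C}\Big(\|w^{(j)}\|_{C^{1,1/4}}+\|w^{(j+1)}\|_{H^1}+\|w^{(j+2)}\|_{H^1}+\sum_{i<j}\|w^{(i)}\|_{H^2}\Big).
\end{equation}
This follows from \eqref{Ibound} with $\beta=2$. Indeed, $w^{(j+1)}$ and $w^{(j+2)}$ occur only as velocities, for which the $C^{1/4}$ norm suffices, except in the term $DM[w^{(j+1)}]q'$. That term is bounded in $L^2$ by Lemma \ref{forms}.

Test the equation with $-\partial_x^2w^{(j)}$, which is in the range of $\Pi$, and use $\|\cdot\|_{C^{1,1/4}}\leq C\|\cdot\|_{H^2}^{3/4}\|\cdot\|_{H^1}^{1/4}$. By induction, $\|w^{(j)}\|_{H^2}\lesssim t^{N-C}$ for $j\leq J+1$.

\subsection{Proof of Lemma \ref{nonlinear}}\label{pnonlinear} Fix $K\geq\max(J+3,30)$. Let $J_0:=K+6$ and $N:=N_0m/2$, where $N_0$ is large depending on $K$. With $\Pi$ and $\chi_\epsilon$ as above, solve the ordinary differential equation
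\[
\Pi\big[\F(\bar q+w)-\F(\bar q)\big]=-\chi_\epsilon\Pi\F(\bar q),\qquad w=0\text{ for }t\leq\epsilon.
\]
We make the bootstrap assumption
\begin{equation}\label{boot}
\sum_{j\leq K-2}\|w^{(j)}\|_{H^2}\leq t^N.
\end{equation}
Then $q:=\bar q+w$ is regular of order $K-2$ and rate $2m$. Recall that $\|\cdot\|_0\lesssim t^{-m}\|\cdot\|_{H^2}$, and that $t^{-C}\leq t^{-m}$ for large $m$.

\emph{Low derivatives.} By \eqref{Ibound} and \eqref{boot},
\[
\F(q)-\F(\bar q)-\LL_{\bar q}w=O_{K-4}(t^{2N-m})\quad\text{in }L^2.
\]
Treat this as a source, and apply the three steps of subsection \ref{plinear} along $\bar q$. This is allowed if $N_0$ is large. We obtain
\begin{equation}\label{low}
e_j\lesssim t^{2N-2m}\quad(j\leq K-5),\qquad\|w^{(j)}\|_{H^2}\lesssim t^{2N-2m}\quad(j\leq K-7).
\end{equation}
The norms $|\cdot|_M$ attached to $q$ and to $\bar q$ are uniformly equivalent.

\emph{High derivatives.} Let $K-4\leq j\leq K$, and write $\mathbf q:=(q,q')$, $\mathbf w:=(w,w')$. We have $\F(q)=(L_v(\mathbf q))'-L_q(\mathbf q)$. For a smooth function $\mathcal G$ the chain rule gives
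\[
\partial_t^j\mathcal G(\mathbf q)=D\mathcal G\cdot\mathbf q^{(j)}+j(D\mathcal G)'\cdot\mathbf q^{(j-1)}+\big(\text{terms in }\mathbf q^{(i)},\ i\leq j-2\big).
\]
Apply this to $L_v$, with $j+1$ in place of $j$, and to $L_q$. Subtract the same identities for $\bar q$, replacing in each product the factor of highest order first. We find that $W=w^{(j)}$ satisfies \eqref{normal} and \eqref{Rs}, with $M,B,A$ evaluated along $q$, with $F=-\F(\bar q)$, and with new remainders $S_1,S_2$.

In each term of $S_1$, $S_2$ or $S_2'$, all factors except the highest involve at most $K/2+2\leq K-7$ time derivatives of $q$, $\bar q$ or $w$. There are two kinds of terms.
\begin{itemize}
\item The highest factor is $\mathbf w^{(i)}$ with $i\leq j-1$. We measure it and the test function in the energy norms. By Lemma \ref{forms} the term is $\lesssim t^{-C}e_i$.
\item The highest factor is a derivative of $\bar q$. Then the term contains a derivative of $w$ of order at most $K-7$, possibly from the difference of the coefficients. By Lemma \ref{forms} and \eqref{low} it is $\lesssim t^{2N-3m-C}$.
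\end{itemize}
So \eqref{Rbounds} holds inductively, and Step 1 gives $e_j\lesssim t^{2N-4m}$ for $j\leq K$.

Finally, repeat Step 3 for $j\leq K-2$, with the same classification of terms. Those in which the highest factor is a derivative of $w$ obey \eqref{H2}, and the others are $\lesssim t^{2N-3m-C}$ in $L^2$. Hence $\|w^{(j)}\|_{H^2}\lesssim t^{2N-5m}$ for $j\leq K-2$. If $N>5m$ and $T$ is small, this improves \eqref{boot}.

Thus $w$ exists on $(0,T]$ and satisfies \eqref{boot}, uniformly in $\nu$ and $\epsilon$. Along a subsequence, $w$ and its first $K-3$ time derivatives converge weakly in $H^2$ and strongly in $C^{1,1/4}$, locally uniformly in $t>0$. The map $\I$ is continuous for this convergence, and $DV$ is affine in $q_{xx}$. So the limit gives a solution $\bar q+w\in\Q_{K-3}$.

\section{Proof of the main theorem, II: completion of the proof}\label{completion}

Let $q\in\Q_J$ be given by Proposition \ref{TechProp}, with $J$ large depending on $k$. We write the equation as
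\begin{equation}\label{ell}
F_1q_{xx}=F_0+\I+c(t).
\end{equation}
Integrating over $\T$ controls $c(t)$ and its derivatives by the other terms. For $t>0$ the geometry is nondegenerate. If $q$ has $j$ time derivatives in $C^{l,1/4}$, then $\I$ has $j-2$ in $C^{l-1,1/4}$, by the Schauder estimates. So $q$ has $j-2$ time derivatives in $C^{l+1,1/4}$. Iterating, we get a solution of \eqref{euler} of class $C^k$ for $t>0$.

It remains to obtain bounds that are uniform as $t\to0$. Every estimate in this section is asserted \emph{also for the time derivatives} of the function concerned, up to an order that starts at $J$ and drops by at most two at each use of \eqref{ell}. The notation $r^{\nu-}$ stands for $r^{\nu-C/m}$. When differentiating in time we freeze the parameter $a$ in the coordinate $\xi$.

\begin{lemma}\label{reg}
If $m$ is large then $q$ is bounded in $C^{3,\gamma}(\T)$ and $p_2$ is bounded in $C^\gamma(\T)$. Moreover, with $\Phi=\int_0^xq'$ and $U:=\Phi/h$,
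\begin{equation}\label{lub}
p_2=U+R,\qquad R=O(r^{3-})\text{ in }C^{1,\gamma}_\xi.
\end{equation}
\end{lemma}

\begin{proof}
We use two criteria, valid for large $m$. A bounded function $f$ is bounded in $C^\gamma(\T)$ if
\begin{equation}\label{crit}
f_x=O(r^{0-})\qquad\text{or}\qquad f=O(r^{2-})\text{ in }C^\gamma_\xi.
\end{equation}
The first follows by integration. For the second, let $r=r(x)\geq r(x')$. If $|x-x'|\leq cr^2$ then $|f(x)-f(x')|\lesssim r^{2-}(|x-x'|/r^2)^\gamma$. Otherwise $|f(x)|+|f(x')|\lesssim r^{2-}\lesssim|x-x'|^\gamma$.

\emph{Two derivatives.} By \eqref{class}, $|q^{(j)}|\lesssim r^2+t^{m-2-j}\lesssim r^{2-}$. So the time derivatives of $q$ are bounded in $\|\cdot\|_\beta$ with $\beta=C/m$, and \eqref{Ibound} shows that $\I$ is bounded. By \eqref{ell}, $q_{xx}$ is bounded. Since $q$ and $h$ are even, it follows that $q_x,h_x=O(r)$. Therefore
\[
\partial_x^iU=O(r^{1-i-}),\qquad i=0,1,2.
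\]

\emph{H\"older curvature.} Write $\psi_2=yU+\chi$. Then $\chi$ vanishes on the boundary of the layer, and $\Delta\chi=-yU_{xx}$. In the strip this reads
\[
\dv(\bA\nabla\chi)=-\eta r^2h^2U_{xx}=O(r^{5-}).
\]
The matrix $\bA$ is now Lipschitz, and its time derivatives are $O(r^{0-})$ in the Lipschitz norm. By \eqref{schauder}, applied also to the differentiated equations, $\chi=O(r^{5-})$ in $C^{1,\gamma}_\xi$. Hence
\[
R=p_2-U=-hh_xU_x+r^{-2}(\bA\nabla\chi)\cdot e_\eta\big|_{\eta=1}
\]
is $O(r^{3-})$ in $C^\gamma_\xi$. By \eqref{crit}, $U$ and $R$ are bounded in $C^\gamma(\T)$. So is $p_1$, by the Schauder estimates in the drop. Thus $\I$ is bounded in $C^\gamma$, and $q$ in $C^{2,\gamma}$.

\emph{One more derivative.} Now $U_{xx}=O(r^{-1-})$ in $C^\gamma_\xi$, and $\bA$ is controlled in $C^{1,\gamma}_\xi$. The version of \eqref{schauder} with one more derivative gives \eqref{lub}. In particular $R_x=O(r^{1-})$ in $C^\gamma_\xi$.

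Let $f$ be $p_2$ or $q'$. Then $f=O(r^{1-})$ and $f_x=O(r^{0-})$. So $fU_x$ satisfies the first criterion in \eqref{crit}, and $fR_x$ satisfies the second. Hence $f\partial_xp_2$ is bounded in $C^\gamma$. Since $\partial_xp_2$ enters $\partial_xb_2$ only through these products, $b_2$ is bounded in $C^{1,\gamma}$. So are $p_1$ and $b_1$. We conclude that
\begin{equation}\label{Ix}
\partial_x\I=\rho_1p_1'-\rho_2p_2'+\rho_2\partial_xb_2-\rho_1\partial_xb_1
\end{equation}
is bounded in $C^\gamma$. By \eqref{ell}, $q$ is bounded in $C^{3,\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $z(\alpha,t):=Z(\alpha+ih(\alpha,t))$, and extend the flow to the lower half-plane by reflection. The trace $v^j$ is a smooth function of $x,q,q_x,q'$ and $p_j$. By Lemma \ref{reg} and the Schauder estimates in the drop, $p_1$ is bounded in $C^{2,\gamma}$. All these bounds hold with several time derivatives, which proves \eqref{ourbound}.

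The path $q^\flat$ is small in $W^{2,\infty}$. The difference $q-q^\flat$ tends to $0$ in $H^2$, and $q$ is bounded in $C^3$, so $q_0\in C^3$ and $q(t)\to q_0$ in $C^2$. Hence the drops are uniformly convex and $\inf|z_\alpha|>0$. At $t=0$ we have $h\approx\sin^2(x/2)$, so they touch at exactly one point. For $t>0$ their distance is $2\tanh(h(0,t)/2)$. Since $\lambda(0,0)=1/4$, this equals $(4+o(1))a(t)$.

Finally, $\sigma\kappa=\I+\text{const}$. Differentiate \eqref{Ix} at $x=0$, where $p_2=h_x=\kappa_x=0$. The contributions of fluid 1 are bounded, and so are those of the terms of $b_2$ containing $q'$. With $\lambda_0:=\lambda(0,0)$ we get
\[
\sigma\kappa_{xx}(0,t)=\rho_2\Big(-\partial_xp_2'+\frac{(\partial_xp_2)^2}{\lambda(0,h)}\Big)+O(1).
\]
By \eqref{lub} we may replace $\partial_xp_2$ by $U_x$, with an error $O(r^{1-})$. At $x=0$,
\[
U_x=\frac{q'}{h}=\frac{\lambda_0m}{t}+O(1),\qquad U_x'=-\frac{\lambda_0m}{t^2}+O(t^{-1}).
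\]
Thus $\sigma\kappa_{xx}(0,t)=(1+o(1))\lambda_0\rho_2m(m+1)t^{-2}$. At this point $\partial_s^2\kappa=\kappa_{xx}/\lambda(0,h)$. Replacing $t$ by $T-t$ and $u^j$ by $-u^j$ gives \eqref{rate} and completes the proof.
\end{proof}

\end{document}
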